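\documentclass[12pt]{article}

\usepackage[tbtags]{amsmath}
\usepackage{amsopn,amsthm,amsfonts,amssymb}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ch}{ch}
\newcommand{\g}{\mathfrak g}
\newcommand{\af}{\mathfrak a}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\theoremstyle{remark}
\newtheorem*{conjecture}{Conjecture}

\begin{document}

\title{An integral form of the Macdonald polynomials for every root system and the Macdonald-Stanley conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A product of hook type is attached to each dominant weight of a reduced root system. It is shown to clear all the denominators of the corresponding Macdonald polynomial with equal parameters. The integrality half of the conjecture of Macdonald and Stanley follows for every root system. The proof localizes a formula of Rodrigues type at the zeros of a principal nilpotent vector field on the affine Grassmannian.
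\end{abstract}

\section{Introduction}

Let $R$ be a reduced irreducible root system of rank $n$, with Weyl group $W$ and weight lattice $P$. For dominant weights, $\mu\le\lambda$ means that $\lambda-\mu$ is a sum of positive roots, and $m_\lambda=\sum_{\nu\in W\lambda}e^\nu$ is the orbit sum. Put $(x;q)_r=\prod_{0\le j<r}(1-q^jx)$, and define a scalar product as the constant term
\begin{equation}\label{1}
(f,g)=\mathrm{CT}\biggl(f\,\bar g\prod_{\alpha\in R}\frac{(e^\alpha;q)_\infty}{(te^\alpha;q)_\infty}\biggr),
\qquad \overline{e^\nu}=e^{-\nu}.
\end{equation}
The Macdonald polynomials $P_\lambda(q,t)$ are determined by \cite{M1,M2}
\begin{align}
\mathrm{(i)}\ & P_\lambda(q,t)=m_\lambda+\sum_{\mu<\lambda}u_{\lambda\mu}(q,t)\,m_\mu,\label{2}\\
\mathrm{(ii)}\ & (P_\lambda(q,t),m_\mu)=0\qquad\text{if }\mu<\lambda.\label{3}
\end{align}
The $u_{\lambda\mu}$ are rational functions. At $q=0$ one gets the Hall-Littlewood polynomials, whose coefficients lie in $\Z[t]$. The limits
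\begin{equation}\label{4}
P^{(k)}_\lambda=\lim_{q\to1}P_\lambda(q,q^k),\qquad k>0,
\end{equation}
are the Jacobi polynomials of Heckman and Opdam. They describe the excited states of the Calogero-Sutherland model attached to $R$. In type $A$ they are the Jack polynomials with parameter $\alpha=1/k$.

In type $A$, multiplication by a product of hook lengths removes every denominator. For the Jack polynomials this is the integrality half of a conjecture of Macdonald and Stanley \cite{St}. Lapointe and Vinet \cite{LV1} deduced it from a Rodrigues formula, and they proposed extending their results to other root systems. Knop and Sahi \cite{KS} proved the positivity half. The $q,t$ version of integrality was obtained in \cite{GT,KN,Kn,LV2,Sa1}.

For a general root system there are the formulas of Sahi \cite{Sa2} and of Ram and Yip \cite{RY}. They have one denominator for each wall crossed by an alcove walk. In type $A$ most of these cancel and only the hooks survive \cite{Le}. For the Koornwinder polynomials, products of hook type appear in the work of Rains \cite{Ra}. We know of no uniform substitute for the hook product, and we propose the following one.

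Let $\Phi=R^\vee$, let $\rho$ and $\rho^\vee$ be the half-sums of the positive roots of $R$ and of $\Phi$, and write $|\gamma|=\langle\rho,\gamma\rangle$ for the height of $\gamma\in\Phi$. Let $\g$ be the complex simple Lie algebra with root system $\Phi$, graded by height. Denote by $E$ and $F$ the sums of its positive and of its negative Chevalley generators. For $\lambda$ dominant and $j\ge0$, the space
\begin{equation}\label{5}
\af_j=\bigoplus_{\gamma\in\Phi^+,\ \langle\lambda,\gamma\rangle>j}\g_\gamma
\end{equation}
is stable under $\ad E$. Let $n_{jl}$ be the dimension of the part of height $l$ of $\af_j/[E,\af_j]$, and set
\begin{equation}\label{6}
c_\lambda(q,t)=\prod_{j\ge0}\prod_{l\ge1}(1-q^jt^l)^{n_{jl}},\qquad
J_\lambda(q,t)=c_\lambda(q,t)\,P_\lambda(q,t).
\end{equation}
Our main result, Theorem~2, states that $J_\lambda(q,t)$ has coefficients in $\Z[q,t]$. In type $A$, with enough variables, $c_\lambda$ is Macdonald's hook product. For $\lambda=\rho$ in type $E_8$ it has $120$ factors, whereas the product over the walls has $1240$. We do not prove the positivity half outside type $A$; it is stated as a conjecture in Section~4.

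The proof combines two known ideas. The first is that motivic Chern classes of Schubert cells obey the recursions of the Hecke algebra. This was shown for finite flag varieties in \cite{AMSS}, and Lemma~1 below is an affine version. The second is localization at the zeros of a vector field \cite{CL}, which Akyildiz and Carrell \cite{AC} applied to a principal nilpotent in order to explain the Kostant-Macdonald identity. Related geometry appears in \cite{Va} and \cite{HH}. The definition \eqref{6}, and the use of these ideas to control denominators, are new as far as we know.

\section{Creation operators}

Let $G$ be the adjoint group of $\g$, with maximal torus $T$ and opposite Borel subgroups $B$ and $B^-$. The cocharacter lattice of $T$ is $P$. The real affine roots $\gamma+j\delta$ correspond to the spaces $\g_\gamma z^j$. The extended affine Weyl group $\widehat W$ consists of the elements $z^\nu u$ with $\nu\in P$ and $u\in W$, and
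\begin{equation}\label{7}
z^\nu(\gamma+j\delta)=\gamma+(j+\langle\nu,\gamma\rangle)\delta.
\end{equation}
It is generated by the reflections $s_0,\dots,s_n$ in the simple affine roots $\alpha_0,\dots,\alpha_n$ and by the elements $\pi$ of length zero. We write $w_0$ for the longest element of $W$ and put
\begin{equation}\label{8}
\Inv(w)=\{\beta>0:\ w^{-1}\beta<0\},\qquad b(\gamma+j\delta)=q^jt^{|\gamma|}.
\end{equation}

Call $w$ \emph{admissible} if every element of $\Inv(w)$ has the form $\gamma+j\delta$ with $\gamma\in\Phi^+$. Initial segments of admissible elements are admissible. For $\lambda$ dominant,
\begin{equation}\label{9}
\Inv(z^\lambda)=\{\gamma+j\delta:\ \gamma\in\Phi^+,\ 0\le j<\langle\lambda,\gamma\rangle\},
\end{equation}
so $z^\lambda$ is admissible. It is the shortest element of $z^\lambda W$.

Call $m$ \emph{minimal} if it is the shortest element of $Wm$. Its inversions are then of the form $-\gamma+j\delta$ with $\gamma\in\Phi^+$ and $j\ge1$, so $w_0m$ is admissible. The set $\Inv(z^\lambda w_0)$ is given by \eqref{9} with $j\le\langle\lambda,\gamma\rangle$. It contains $\Phi^+$, and hence $z^\lambda w_0=w_0m$ for a minimal $m$.

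The affine Hecke algebra $\mathcal H$ over $\mathbb K=\mathbb Q(q,t^{1/2})$ has a basis $U_v$, $v\in\widehat W$, with $U_uU_v=U_{uv}$ when the lengths add, and
\begin{equation}\label{10}
U_i^2=(1-t)U_i+t,\qquad U_i=U_{s_i}.
\end{equation}
Let $W(t)$ and $W_\mu(t)$ be the Poincar\'e polynomials of $W$ and of the stabilizer of $\mu$. The idempotent
\begin{equation}\label{11}
\eps=W(t)^{-1}\sum_{u\in W}t^{\ell(w_0)-\ell(u)}U_u
\end{equation}
satisfies $U_i\eps=\eps U_i=\eps$ for $1\le i\le n$.

The creation operators are Cherednik's intertwiners. For admissible $w$, define $\Theta_w\in\mathcal H$ by $\Theta_1=1$, $\Theta_{w\pi}=\Theta_wU_\pi$ and
\begin{equation}\label{12}
\Theta_{ws_i}=\Theta_w\Bigl(U_i+\frac{(1-t)b}{1-b}\Bigr),\qquad b=b(w\alpha_i),\quad ws_i>w.
\end{equation}
Lemma~1 will show that $\Theta_w$ does not depend on the reduced word. For $m$ minimal we have $\Theta_{w_0m}=\Theta_{w_0}\tau_m$. Here $\tau_m$ is the product of the factors \eqref{12} along a reduced word for $m$, and an inversion $-\gamma+j\delta$ of $m$ contributes $b=q^jt^{|\gamma|}$.

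We quote the following facts \cite{Ch2,M2,RY}. The element $U_i$ is $t^{1/2}T_i^{-1}$ in the notation of \cite{RY}, and we read products in the reverse order.
\begin{itemize}
\item[(A)] The Satake isomorphism $\sigma$ from $\eps\mathcal H\eps$ to $\mathbb K[P]^W$ satisfies, for $\mu$ dominant,
\begin{equation}\label{13}
\sigma(\eps U_{z^\mu}\eps)=t^{\langle\mu,\rho^\vee\rangle}\,\frac{W_\mu(t)}{W(t)}\,P_\mu(0,t).
\end{equation}
\item[(B)] If $m$ is minimal and lies in $Wz^\lambda W$, then $\sigma(\eps\tau_m\eps)$ is a multiple of $P_\lambda(q,t)$.
\item[(C)] Under the usual identification of $\eps\mathcal H$ with $\mathbb K[P]$, the elements $\eps\tau_m$, $m$ minimal, are the nonsymmetric Macdonald polynomials up to powers of $t^{1/2}$. The elements $\eps U_m$ are their values at $q=0$.
\end{itemize}

These give a formula of Rodrigues type. For each $i\ge1$ there is a reduced word for $w_0$ that begins with $s_i$. The first factor of $\Theta_{w_0}$ is then $U_i+t$, so $U_i\Theta_{w_0}=\Theta_{w_0}$. Comparing the coefficients of $U_{w_0}$ gives $\Theta_{w_0}=W(t)\eps$. Next, for $i\ge1$ the factor in \eqref{12} acts on $\eps$ by the nonzero scalar $(1-tb)/(1-b)$. Therefore $\Theta_{z^\lambda}\eps$ is a multiple of $\Theta_{z^\lambda w_0}\eps=W(t)\,\eps\tau_m\eps$, and (B) yields
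\begin{equation}\label{14}
\Theta_{z^\lambda}\eps\in\eps\mathcal H\eps,\qquad
\sigma(\Theta_{z^\lambda}\eps)\in\mathbb K\,P_\lambda(q,t).
\end{equation}
The product $\Theta_{z^\lambda}$ has $\langle\lambda,2\rho^\vee\rangle$ denominators. In general they are not seen to cancel factor by factor, so we turn to geometry.

\section{The geometric formula}

Let $I\subset G[[z]]$ be the preimage of $B$ under evaluation at $z=0$, and let $I^-\subset G[z^{-1}]$ be the preimage of $B^-$ under evaluation at $z=\infty$. In the affine flag variety $\Fl=G((z))/I$, consider
\begin{equation}\label{15}
C_w=IwI/I,\qquad X^v=I^-vI/I.
\end{equation}
We use the standard properties of these cells \cite{Ku}. The product $N_w$ of the root subgroups $x_\beta$, $\beta\in\Inv(w)$, is a group that acts simply transitively on $C_w$. The intersection $C_w\cap X^v$ is empty unless $v\le w$, and it is a point when $v=w$. In the affine Grassmannian $\Gr=G((z))/G[[z]]$, put $V_\lambda=Iz^\lambda$ for $\lambda$ dominant. The projection $\Fl\to\Gr$ maps $C_{z^\lambda}$ isomorphically onto $V_\lambda$.

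The cocharacter $\rho$ of $T$ and the rotation of the loop define an action of $S=(\C^*)^2$ that preserves all these cells. We choose the basic characters $q,t$ of $S$ so that a linear coordinate on $\g_\gamma z^j$ has character $q^jt^{|\gamma|}$. Thus $C_w$ is an affine space whose coordinates have the characters $b(\beta)$, $\beta\in\Inv(w)$.

We now recall the equivariant motivic Chern class \cite{BSY,FRW,AMSS}. Let $X$ be a smooth quasi-projective $S$-variety. To each equivariant morphism $p:Y\to X$ of quasi-projective $S$-varieties is attached a class $mC_y(Y\to X)\in K_S(X)[y]$. It is additive when $Y$ is cut into an invariant closed subset and its complement. It equals $\sum_ry^rp_*[\Omega^r_Y]$ when $Y$ is smooth and $p$ is proper. It commutes with proper push-forward, with external products and with restriction to invariant open subsets of $X$.

At an isolated fixed point $x\in X$, define
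\begin{equation}\label{16}
\ind_x(Y)=\frac{mC_{-t}(Y\to X)|_x}{\prod_b(1-b)},
\end{equation}
where $b$ runs over the characters of $T^*_xX$. We omit $x$ when $X$ is a cell and $x$ is its origin. The index is additive and multiplicative, and it has three further properties.
\begin{itemize}
\item[(a)] An affine line whose coordinate has character $b$ has index $(1-tb)/(1-b)$.
\item[(b)] If $X\to X'$ is a proper map of smooth varieties with finitely many fixed points, then $\ind_{x'}(Y)=\sum_{x\mapsto x'}\ind_x(Y)$. This is the localization formula.
\item[(c)] Let $X=C_w$ with $w$ admissible. If $Y$ is smooth and proper over $X$, then $\ind(Y)=\sum_{i,r}(-1)^i(-t)^r\ch H^i(Y,\Omega^r_Y)$.
\end{itemize}
In (c) the weight spaces are finite-dimensional, because $t$ occurs to a positive power in the character of every coordinate of $X$.

We can now express the Macdonald polynomials through these indices.

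\begin{theorem}
For every dominant weight $\lambda$,
\begin{equation}\label{17}
P_\lambda(q,t)=\sum_{\mu\le\lambda}t^{-\langle\lambda-\mu,\rho^\vee\rangle}\,
\ind(V_\lambda\cap I^-z^\mu)\,P_\mu(0,t),
\end{equation}
the sum being over dominant weights.
\end{theorem}

For example, take $R=A_1$ and $\lambda=2\omega$. The coordinates $a_0,a_1$ of $V_\lambda$ have characters $t$ and $qt$, and the stratum $\mu=0$ is the set $a_1\ne0$. Its index is $(1+t)(1-t)qt/(1-qt)$. So \eqref{17} gives the familiar identity $P_{2\omega}(q,t)=P_{2\omega}(0,t)+q(1-t^2)/(1-qt)$.

The theorem rests on the following lemma.

\begin{lemma}
For every admissible $w$,
\begin{equation}\label{18}
\Theta_w=\sum_{v}\ind(C_w\cap X^v)\,U_v.
\end{equation}
\end{lemma}

\begin{proof}
Write $\phi_w(v)=\ind(C_w\cap X^v)$. We show that the right side of \eqref{18} satisfies the recursion that defines $\Theta_w$. Right multiplication by $\pi$ is an equivariant automorphism of $\Fl$ that carries $C_w$ to $C_{w\pi}$ and $X^v$ to $X^{v\pi}$, which settles the elements of length zero.

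Now let $s=s_i$ and suppose that $ws>w$ is admissible. Put $\beta=w\alpha_i$ and $b=b(\beta)$. By \eqref{10}, we must prove that for every $v$ with $v<vs$,
\begin{align}
\phi_{ws}(vs)&=\phi_w(v)+\frac{1-t}{1-b}\,\phi_w(vs),\label{19}\\
\phi_{ws}(v)&=\frac{(1-t)b}{1-b}\,\phi_w(v)+t\,\phi_w(vs).\label{20}
\end{align}

Let $p$ be the $\mathbb P^1$-bundle from $\Fl$ to the partial flag variety of type $s$. It maps $C_w$ isomorphically onto a cell $\bar C$, and $\widetilde C=p^{-1}(\bar C)$ is the union of $C_w$ and $C_{ws}$. The fixed points of $\widetilde C$ are $w$ and $ws$. Put $\bar X=p(X^v)$. Then $p^{-1}(\bar X)=X^v\sqcup X^{vs}$, and $p$ maps $X^{vs}$ isomorphically onto $\bar X$. In particular $\bar C\cap\bar X$ has index
\[
\psi=\phi_w(v)+\phi_w(vs).
\]
Over $\bar C$, the cell $C_{ws}$ is the product of $\bar C$ with a line whose coordinate has character $b$. Hence, by (a),
\begin{equation}\label{21}
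\phi_{ws}(v)+\phi_{ws}(vs)=\frac{1-tb}{1-b}\,\psi.
\end{equation}
Applying (b) to $\widetilde C\to\bar C$ and $Y=\widetilde C\cap X^{vs}$ gives
\begin{equation}\label{22}
\phi_{ws}(vs)+\ind_w(\widetilde C\cap X^{vs})=\psi.
\end{equation}

It remains to compute the second term of \eqref{22}. The points $u\,x_{-\beta}(a)\,wI$, with $u\in N_w$ and $a\in\C$, form an invariant open neighborhood of $w$ in $\widetilde C$, isomorphic to $N_w\times\C$. Let $N^-\subset I^-$ be the preimage of the unipotent radical of $B^-$. The group $wN^-w^{-1}$ contains $N_w$ and $x_{-\beta}$, and multiplication identifies it with $(N^-\cap wN^-w^{-1})\times N_w$. We can therefore write
\[
u\,x_{-\beta}(a)=g\,u',\qquad g\in N^-,\quad u'\in N_w,
\]
where $u'$ depends regularly and equivariantly on $(u,a)$. Since $u'x_{-\beta}(-a)=g^{-1}u$, the map $(u,a)\mapsto(u',a)$ is an automorphism of $N_w\times\C$. The point $u\,x_{-\beta}(a)\,wI$ lies in $X^{vs}$ exactly when $u'wI$ does. So near $w$ the set $\widetilde C\cap X^{vs}$ is the product of $C_w\cap X^{vs}$ with a line whose coordinate has character $b^{-1}$. Thus
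\[
\ind_w(\widetilde C\cap X^{vs})=\frac{1-tb^{-1}}{1-b^{-1}}\,\phi_w(vs)=\frac{t-b}{1-b}\,\phi_w(vs).
\]
Substituting in \eqref{22} gives \eqref{19}. Subtracting \eqref{19} from \eqref{21} gives \eqref{20}.
\end{proof}

\begin{proof}[Proof of Theorem 1]
For $\nu\in P$, let $[\nu]$ be the common value of $U_v\eps$ for $v\in z^\nu W$. These elements form a basis of $\mathcal H\eps$. The preimage of $I^-z^\nu$ in $\Fl$ is the union of the $X^v$ with $v\in z^\nu W$. So Lemma~1 gives
\begin{equation}\label{23}
\Theta_{z^\lambda}\eps=\sum_{\nu\in P}a_\nu[\nu],\qquad a_\nu=\ind(V_\lambda\cap I^-z^\nu).
\end{equation}
Let $1\le i\le n$ and $\langle\nu,\alpha_i\rangle>0$. Then
\[
U_i[s_i\nu]=[\nu],\qquad U_i[\nu]=(1-t)[\nu]+t[s_i\nu].
\]
By \eqref{14}, the element \eqref{23} is fixed by $U_i$ on the left, so $a_{s_i\nu}=t\,a_\nu$. It follows that for $\mu$ dominant,
\[
\sum_{\nu\in W\mu}a_\nu=a_\mu\,\frac{W(t)}{W_\mu(t)}.
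\]
Multiply \eqref{23} on the left by $\eps$ and apply $\sigma$. By \eqref{13},
\[
\sigma(\Theta_{z^\lambda}\eps)=\sum_{\mu\text{ dominant}}t^{\langle\mu,\rho^\vee\rangle}a_\mu\,P_\mu(0,t).
\]
The left side is a multiple of $P_\lambda(q,t)$ by \eqref{14}. Since $a_\lambda=1$ and $a_\mu=0$ unless $\mu\le\lambda$, the multiple is $t^{\langle\lambda,\rho^\vee\rangle}$.
\end{proof}

\section{The conjecture of Macdonald and Stanley}

Write
\begin{equation}\label{24}
J^{(k)}_\lambda=\prod_{j,l}(j+kl)^{n_{jl}}\;P^{(k)}_\lambda=\sum_{\mu\le\lambda}v_{\lambda\mu}(k)\,m_\mu.
\end{equation}
With this normalization the conjecture of Macdonald and Stanley can be stated for every root system.

\begin{conjecture}
The $v_{\lambda\mu}(k)$ are polynomials in $k$ with nonnegative integer coefficients.
\end{conjecture}

We prove everything in this statement except the sign, and we do so before taking the limit \eqref{4}.

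\begin{theorem}
For every reduced irreducible root system and every dominant weight $\lambda$, the coefficients of $J_\lambda(q,t)$ in the bases $m_\mu$ and $P_\mu(0,t)$ belong to $\Z[q,t]$. The coefficients $v_{\lambda\mu}(k)$ belong to $\Z[k]$.
\end{theorem}

The denominators in \eqref{17} come from the coordinates of $V_\lambda$. The strata have a symmetry that makes most of these coordinates irrelevant. Indeed, the one-parameter group $\exp(\C F)$ lies both in $I^-$ and in $G[[z]]$. It is normalized by $S$, which acts on $F$ through the character $t$. Let $H=\exp(\C F)\rtimes S$. This connected group preserves the smooth variety $O=G[[z]]z^\lambda$, in which $V_\lambda$ is open. It fixes the point $z^\lambda$, and it preserves each stratum $O\cap I^-z^\mu$.

\begin{lemma}
For every $H$-stable locally closed subvariety $Z$ of $O$,
\begin{equation}\label{25}
c_\lambda(q,t)\,\ind(V_\lambda\cap Z)\in\Z[q^{\pm1},t^{\pm1}].
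\end{equation}
\end{lemma}

\begin{proof}
We first reduce to the smooth case. Consider all $H$-varieties that are locally closed in an $H$-variety projective over $O$. Modulo the additivity relations, each of them is an integral combination of smooth $H$-varieties projective over $O$. This follows by induction on the dimension. The group $H$ preserves irreducible components, so we may assume that the variety is irreducible. Its closure has an $H$-equivariant projective resolution \cite[3.9.1]{Ko}, which differs from it by $H$-varieties of the same kind and of smaller dimension.

It is therefore enough to prove \eqref{25} for the preimage $Y$ of $V_\lambda$ in a smooth $H$-variety projective over $O$. Let $p:Y\to V_\lambda$ be the projection and let $A=\C[V_\lambda]$. The element $F$ defines a derivation $D$ of $A$ and a vector field on $Y$, and $p$ intertwines the two. Let $\iota$ be contraction with this vector field. It multiplies characters by $t$, so
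\begin{equation}\label{26}
K:\qquad\cdots\xrightarrow{\ \iota\ }t^2\,\Omega^2_Y\xrightarrow{\ \iota\ }t\,\Omega^1_Y\xrightarrow{\ \iota\ }\mathcal O_Y
\end{equation}
is a complex of $S$-equivariant coherent sheaves. By (c),
\begin{equation}\label{27}
\ind(Y)=\sum_i(-1)^i\ch\mathbb H^i(Y,K).
\end{equation}

Since $p$ is proper, each $\mathbb H^i(Y,K)$ is a finitely generated $A$-module. For $a\in A$ and a local form $\eta$,
\[
\iota\bigl(d(p^*a)\wedge\eta\bigr)+d(p^*a)\wedge\iota\eta=p^*(Da)\,\eta.
\]
Multiplication by $Da$ on $K$ is thus homotopic to zero. Hence the modules in \eqref{27} are annihilated by the ideal $\mathfrak d$ generated by $D(A)$.

Let $\mm\subset A$ be the ideal of the point $z^\lambda$. This point is fixed by $H$, so $\mathfrak d\subset\mm$, and $\mm/(\mathfrak d+\mm^2)$ is the cokernel of $D$ on $\mm/\mm^2$. The tangent space at $z^\lambda$ is
\[
\g[[z]]\big/\bigl(\g[[z]]\cap\Ad(z^\lambda)\g[[z]]\bigr),
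\]
and the linear part of the vector field is $\pm\ad F$. By means of the Killing form, $\mm/\mm^2$ is identified with
\[
\bigoplus_{j\ge0}\ \bigoplus_{\gamma\in\Phi^+,\ \langle\lambda,\gamma\rangle>j}\g_{-\gamma}.
\]
Here the summand indexed by $(j,\gamma)$ has character $q^jt^{|\gamma|}$, and $D$ acts as $\pm\ad F$. The Chevalley involution turns this space into $\bigoplus_j\af_j$ and the operator into $\pm\ad E$. Therefore the character $q^jt^l$ occurs in $\mm/(\mathfrak d+\mm^2)$ exactly $n_{jl}$ times.

The ring $A$ is positively graded by the exponent of $t$. By the graded form of Nakayama's lemma, $A/\mathfrak d$ is a quotient of a polynomial ring with $n_{jl}$ generators of character $q^jt^l$. Each module in \eqref{27} is finitely generated over this polynomial ring, and so has a finite free graded resolution over it. Its character is then a Laurent polynomial with integer coefficients divided by $c_\lambda(q,t)$.
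\end{proof}

\begin{proof}[Proof of Theorem 2]
By Theorem~1 and Lemma~2, the coefficients of $J_\lambda(q,t)$ in the basis $P_\mu(0,t)$ lie in $\Z[q^{\pm1},t^{\pm1}]$. That basis is related to the $m_\mu$ by a unitriangular matrix over $\Z[t]$. So it suffices, for the first assertion, to exclude negative powers in $c_\lambda u_{\lambda\mu}$.

The Gram matrix of the $m_\mu$, $\mu<\lambda$, for the scalar product \eqref{1} is continuous near $q=t=0$ and is positive definite at that point. By \eqref{2} and \eqref{3}, the $u_{\lambda\mu}$ are bounded for real $(q,t)$ near the origin. A Laurent polynomial that is bounded near the origin is a polynomial.

For the second assertion, let $N=\sum n_{jl}$. Write $c_\lambda u_{\lambda\mu}=\sum_d Q_d(1-q,1-t)$, with $Q_d$ homogeneous of degree $d$ and with integer coefficients. Put $t=q^k$ and let $q\to1$. Then
\[
\frac{1-t}{1-q}\to k,\qquad \frac{c_\lambda}{(1-q)^N}\to\prod_{j,l}(j+kl)^{n_{jl}},
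\]
and $u_{\lambda\mu}$ has a finite limit for every $k>0$. This forces $Q_d=0$ for $d<N$, and then $v_{\lambda\mu}(k)=Q_N(1,k)\in\Z[k]$.
\end{proof}

We now make $c_\lambda$ explicit. Let $d_1,\dots,d_n$ be the degrees of $W$. By Kostant's theorem \cite{Kos}, the centralizer $\g^E$ has a homogeneous basis $\xi_1,\dots,\xi_n$ of heights $d_i-1$. Choose this basis so that each $\g^E\cap\af_j$ is spanned by a part of it. This is automatic unless two degrees coincide. Let $\ell_i(\lambda)$ be the least value of $\langle\lambda,\gamma\rangle$ over the roots $\gamma$ that occur in $\xi_i$. Thus $\xi_i\in\af_j$ exactly when $j<\ell_i(\lambda)$. Comparing the kernel and the cokernel of $\ad E$ on each $\af_j$, height by height, we find
\begin{equation}\label{28}
c_\lambda(q,t)=\prod_{i=1}^n(t^{d_i};q)_{\ell_i(\lambda)}\prod_{\gamma\in\Phi^+}
\frac{(t^{|\gamma|};q)_{\langle\lambda,\gamma\rangle}}{(t^{|\gamma|+1};q)_{\langle\lambda,\gamma\rangle}}.
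\end{equation}
So $c_\lambda$ has $\sum_i\ell_i(\lambda)$ factors. By the evaluation formula \cite{Ch1}, the second product in \eqref{28} is the reciprocal of $t^{\langle\lambda,\rho^\vee\rangle}P_\lambda(t^{\rho^\vee})$, where $e^\nu(t^{\rho^\vee})=t^{\langle\nu,\rho^\vee\rangle}$. The integral form is therefore characterized by
\begin{equation}\label{29}
J_\lambda(t^{\rho^\vee})=t^{-\langle\lambda,\rho^\vee\rangle}\prod_{i=1}^n(t^{d_i};q)_{\ell_i(\lambda)}.
\end{equation}
This also shows how much of $c_\lambda$ is needed. An irreducible factor of $c_\lambda$ that does not divide the right side of \eqref{29} occurs in the common denominator of $P_\lambda$ with its full multiplicity.

In type $A_{N-1}$ we may take $\xi_r=E^r$, so that $\ell_r(\lambda)=\min_a(\lambda_a-\lambda_{a+r})$. If $\lambda$ is a partition with at most $N/2$ parts, this minimum is $\lambda_{N-r}$. The product in \eqref{29} becomes $\prod_i(t^{N-i+1};q)_{\lambda_i}$. By \cite[VI (6.17)]{M3}, we then have
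\[
c_\lambda(q,t)=\prod_{s\in\lambda}\bigl(1-q^{a(s)}t^{l(s)+1}\bigr),
\]
where $a(s)$ and $l(s)$ are the arm and the leg of the cell $s$. Theorem~2 thus contains the integrality of the Jack polynomials \cite{LV1} and of the Macdonald polynomials of type $A$. In this range the Conjecture holds by \cite{KS}.

For any $R$ and $\lambda=\rho$, the space $\af_j$ is spanned by the roots of height greater than $j$. Since $\ad E$ maps each positive height onto the next,
\begin{equation}\label{30}
c_\rho(q,t)=\prod_{\gamma\in\Phi^+}\bigl(1-q^{|\gamma|-1}t^{|\gamma|}\bigr),\qquad \ell_i(\rho)=d_i-1.
\end{equation}
By \eqref{29}, the exponent of $1-q^{l-1}t^l$ in \eqref{30} cannot be lowered unless $l$ is a proper divisor of a degree.

The same argument treats the nonsymmetric polynomials. Let $m$ be minimal. For $j\ge0$, let $\af_j(m)$ be the sum of the $\g_\gamma$ with $\gamma+j\delta\in\Inv(w_0m)$. It is stable under $\ad E$. Let $n_{jl}(m)$ be the dimension of the part of height $l$ of $\af_j(m)/[E,\af_j(m)]$.

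\begin{theorem}
For every minimal $m$, the nonsymmetric Macdonald polynomial $\eps\tau_m$ satisfies
\begin{equation}\label{31}
\prod_{j\ge1}\prod_{l\ge1}(1-q^jt^l)^{n_{jl}(m)}\;\eps\tau_m\ \in\sum_{v\text{ minimal}}\Z[q,t]\,\eps U_v.
\end{equation}
\end{theorem}

\begin{proof}
Put $w=w_0m$. We have $\Theta_w=W(t)\,\eps\tau_m$. So by Lemma~1 and \eqref{11}, the coefficient of $\eps U_v$ in $\eps\tau_m$ is $\ind(C_w\cap X^{w_0v})$.

Since $w$ is the longest element of $Ww$, the cell $C_w$ is open in the smooth variety $G[[z]]wI/I$. The group $H$ acts on this variety, fixes $w$ and preserves its intersections with the $X^{w_0v}$. The tangent space at $w$ is the quotient of $\g[[z]]$ with roots $\Inv(w)$. The proof of Lemma~2 now applies word for word, with $\af_j(m)$ in place of $\af_j$. It shows that the coefficient is a Laurent polynomial over $\Z$ divided by $\prod_{j\ge0,\,l\ge1}(1-q^jt^l)^{n_{jl}(m)}$.

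On the other hand, the definition of $\tau_m$ shows that the coefficient is an element of $\Z[q,t]$ divided by a product of factors $1-q^jt^l$ with $j\ge1$. Such factors are prime to $q$, to $t$ and to every $1-t^l$. Unique factorization in $\Z[q,t]$ gives \eqref{31}.
\end{proof}

\section{Conclusion}

The hook product of type $A$ has been identified with the product over the cotangent weights, at the origin, of the zero scheme of a principal nilpotent vector field. In that form it makes sense for every root system, and it yields integral forms of the symmetric and nonsymmetric Macdonald polynomials.

Two questions are left open. The first is the sign in the Conjecture. Sahi's formula \cite{Sa2} gives nonnegative coefficients after multiplication by the product over all the walls, but this does not imply that they remain nonnegative after the cancellations established here. The second concerns unequal parameters, and in particular the Koornwinder polynomials. Our argument does not reach them, because the complex \eqref{26} carries the single parameter $t$.

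\end{document}
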